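# Exact matrix completion from $O(n(r+\log n))$ entries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Candès and Recht proved that nuclear norm minimization recovers an $n\times n$ matrix of rank $r$ with uniformly random singular vectors from $Cn^{5/4}r\log n$ random entries. The best subsequent results give $Cn(r+\log n)\log n$ in this model. We prove that $Cn(r+\log n)$ entries suffice, and that this is optimal up to the constant. In particular, for $r\ge\log n$ the sample size is proportional to the number of degrees of freedom, with no logarithmic factor. The result covers rectangular matrices and subgaussian factors, and it extends to adversarial noise and to a constant fraction of gross errors. We also prove a version for fixed matrices.

## 1. Introduction

Let $M\in\mathbb R^{n_1\times n_2}$ have rank $r\ge1$. Put $n=\max(n_1,n_2)\ge2$ and $n_0=\min(n_1,n_2)$. We observe $M$ on a uniformly random set $\Omega$ of $m\le n_1n_2$ positions and solve

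$$\text{minimize }\|X\|_*\quad\text{subject to}\quad P_\Omega X=P_\Omega M,\tag{1}$$

where $P_\Omega$ sets the entries outside $\Omega$ to zero.

We write $|x|$ for the Euclidean norm, and $\|X\|$, $\|X\|_F$, $\|X\|_*$ for the spectral, Frobenius and nuclear norms. We put $\|X\|_1=\sum_{ij}|X_{ij}|$. For subspaces $\mathcal U\subset\mathbb R^{n_1}$ and $\mathcal V\subset\mathbb R^{n_2}$, let $U,V$ be matrices whose columns are orthonormal bases, and let $P_U=UU^\top$, $P_V=VV^\top$. Let $\mathcal M$ be the set of matrices with column space contained in $\mathcal U$ and row space contained in $\mathcal V$. An $r$-dimensional subspace $\mathcal U\subset\mathbb R^d$ is *$\mu$-incoherent* if $|U^\top e_i|^2\le\mu r/d$ for all $i$.

### 1.1 Previous results

In the *random orthogonal model* of Candès and Recht [1], the left and the right singular vectors of $M$ are uniformly random orthonormal families, possibly dependent on each other. Theorem 1.1 of [1] shows that (1) recovers $M$ when $m\ge Cn^{5/4}r\log n$, with exponent $6/5$ if $r\le n^{1/5}$. It is derived from a bound for incoherent matrices. Section 8.1 of [1] asks how close the sample size can come to the number of degrees of freedom.

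Candès and Tao [2], Gross [3] and Recht [4] reduced the excess over $nr$ to powers of $\log n$. Under $\mu$-incoherence alone, the successive records are as follows.

| Source | Sufficient sample size, up to a constant |
|---|---|
| Chen [5] | $\mu nr\log^2n$ |
| Ding and Chen [6] | $\mu nr\log(2\mu r)\log n$ |
| Hariri [7]; Yan et al. [8] | $\mu nr\log n$ |

The last bound is optimal for the worst $\mu$-incoherent matrices [2, 7, 8]. In the square random orthogonal model, $\mu r\asymp r+\log n$ with high probability. The best known guarantee for (1) in that model is therefore

$$m\ge Cn(r+\log n)\log n .$$

It is vacuous when $r\gtrsim n/\log n$.

For other algorithms, Keshavan, Montanari and Oh [9] obtain $O(n\log n)$ when the rank, incoherence and condition number are bounded. Kelner et al. [10] obtain $nr^{1+o(1)}$ times logarithmic factors for a class of subspaces that includes random ones.

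### 1.2 New results

A *$\sigma$-subgaussian subspace of $\mathbb R^d$ with $r$ generators* is the column span of a random $d\times r$ matrix $G$ whose rows $g_i$ are independent and satisfy

$$\mathbb E\,g_ig_i^\top=I_r,\qquad \mathbb E\,e^{\langle g_i,x\rangle}\le e^{\sigma^2|x|^2/2}\quad(x\in\mathbb R^r).$$

Standard Gaussian entries give a uniformly distributed subspace, with $\sigma=1$. Independent random signs are another example.

**Theorem 1.** *For every $\sigma$ there are $C,c>0$ with the following property. Let $\mathcal U\subset\mathbb R^{n_1}$ and $\mathcal V\subset\mathbb R^{n_2}$ be $\sigma$-subgaussian subspaces with $r$ generators. They may depend on each other arbitrarily. Let $\Omega$ be a uniformly random set of $m$ positions, independent of the pair. If*

$$m\ge C\,n\,(r+\log n),$$

*then with probability at least $1-e^{-cm/n}$ both of the following hold.*

*(a) Every $M\in\mathcal M$ is the unique solution of (1).*

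*(b) For all $M,\widehat M\in\mathbb R^{n_1\times n_2}$ with $\|\widehat M\|_*\le\|M\|_*$,*

$$\frac{\|\widehat M-M\|_1}{n_1n_2}\le 4\,\frac{\|P_\Omega(\widehat M-M)\|_1}{m}+C\sqrt{\frac nm}\;\frac{\|M-P_UMP_V\|_*}{\sqrt{n_1n_2}} .$$

Part (a) strengthens Theorem 1.1 of [1]. It improves on what [7, 8] give in that model by a factor of $\log n$ at every rank, and it allows ranks up to a constant multiple of $n_0$.

Part (b) covers approximately low-rank matrices and adversarial noise. Suppose the data $Y$ satisfy $\|P_\Omega(Y-M)\|_1\le m\eta$, and $\widehat M$ minimizes $\|X\|_*$ subject to $\|P_\Omega(Y-X)\|_1\le m\eta$. Then the first term on the right is at most $8\eta$, in every dimension.

The sample size in Theorem 1 is optimal up to the constant.

**Proposition 2.** *Let $M=U\Sigma V^\top$ be $n\times n$, where $U,V$ are independent uniformly random orthonormal $r$-frames and $\Sigma$ is positive diagonal. If $m\le n(r+\log n)/3$, then with probability tending to $1$ as $n\to\infty$, the matrix $M$ does not solve (1), and infinitely many matrices of rank at most $r$ agree with $M$ on $\Omega$.*

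The proof of Theorem 1 rests on a deterministic property of subspaces. Throughout the paper,

$$\delta=1/32 .$$

A vector is *$s$-sparse* if it has at most $s$ nonzero entries. Let $\mathcal Q_{k,s}$ be the set of $d\times k$ matrices with orthonormal columns whose range is spanned by $s$-sparse vectors. The columns themselves need not be sparse.

**Definition.** Let $\kappa\ge1$. An $r$-dimensional subspace $\mathcal U\subset\mathbb R^d$ is *$\kappa$-spread* if

$$\|U^\top Q\|_F\le\delta\sqrt k\qquad\text{for all }1\le k\le r\text{ and all }Q\in\mathcal Q_{k,\lfloor d/\kappa\rfloor}.$$

Such a $Q$ has at most $kd/\kappa$ nonzero rows. If $\mathcal U$ is $\mu$-incoherent, this gives $\|U^\top Q\|_F^2\le k\mu r/\kappa$. So every $\mu$-incoherent subspace is $\delta^{-2}\mu r$-spread. We will show that random subspaces are $O(1)$-spread.

**Theorem 3 (fixed matrices).** *There is an absolute constant $C$ with the following property. Let $\mathcal U,\mathcal V$ be fixed $r$-dimensional subspaces that are $\mu$-incoherent and $\kappa$-spread, and let $q\ge\log(2n)$. If*

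$$m\ge Cn\left(\kappa(\kappa+\mu)r+q\sqrt{\kappa\mu r}\right),$$

*then with probability at least $1-2e^{-q}$ every $M\in\mathcal M$ is the unique solution of (1).*

For bounded $\kappa$ and $\mu$, this replaces $nr\log n$ by $n(r+\sqrt r\log n)$, which is $O(nr)$ once $r\ge\log^2n$. For large $\kappa$, the worst-case bound of [7, 8] can be the better one.

**Theorem 4 (gross errors).** *For every $\sigma$ there are $C,c,c_0>0$ with the following property. Let $\mathcal U,\mathcal V$ be as in Theorem 1. Independently of them, put each position in $\Omega$ independently with probability $p$, and mark each position of $\Omega$ independently with probability $\tau<1/2$. Suppose that*

$$(1-2\tau)^2pn_0\ge C(r+\log n).$$

*Then the following holds with probability at least $1-\exp(-c(1-2\tau)^2pn_0)$. For every $M\in\mathcal M$ and every $Y$ that agrees with $M$ on the unmarked positions of $\Omega$, the unique minimizer of*

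$$\|X\|_*+\frac{c_0}{\sqrt{pn}}\,\|P_\Omega(X-Y)\|_1$$

*is $M$.*

The standard guarantees for this program [11, 12] apply to general incoherent matrices and require $pn_0\gtrsim\mu r\log^2n$.

### 1.3 Method

The analyses in [1–8] construct a dual certificate. We work with perturbations $H$ directly. For a suitable norm $N$ and scale $\gamma$, we prove the deterministic inequality

$$\|M+H\|_*-\|M\|_*\ge\tfrac12N(H)-8\gamma\|H\|_1 .$$

The random sample is used only once, to show that $\gamma\|H\|_1\le N(H)/32$ for all $H$ vanishing on $\Omega$.

Several ingredients have precedents.

- The dual of $N$ is related to Chen's row and column norm [5].
- The sampling step adapts Rademacher bounds for the trace norm [13, 14].
- The case $k=1$ of the spread condition is the uncertainty principle of Lyubarskii and Vershynin [15].
- The passage from symmetric functions to fractional power sums in Lemma 5 goes back to [16].
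- Sign-pattern counting was applied to low-rank prediction in [17].

## 2. Results used

We write $\|\cdot\|_{L^q}$ for the $L^q$ norm of a random variable, with $q\ge1$. Constants $C,c>0$ may change from line to line. They depend only on $\sigma$, and are absolute when no random subspace is involved.

**(T1) Partition theorem** (Marcus, Spielman and Srivastava [18, Corollary 1.5]). Suppose finitely many vectors satisfy $\sum_jy_jy_j^\top\preceq I$ and $|y_j|\le\alpha$. For every integer $b\ge1$ there is a partition $J_1,\dots,J_b$ of the indices such that, for each $t$,

$$\Big\|\sum_{j\in J_t}y_jy_j^\top\Big\|\le(b^{-1/2}+\alpha)^2 .$$

The cited statement assumes $\sum_jy_jy_j^\top=I$. The form above follows by appending vectors of norm at most $\alpha$.

**(T2) Sign patterns** (Warren [19]; in this form, [20, Corollary 2.1]). A list of $P\ge v$ real polynomials of degree at most $D$ in $v$ variables takes at most $(8eDP/v)^v$ sign vectors in $\{-1,0,1\}^P$.

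**(T3) Smallest singular value** [21, Theorem 4.6.1]. For $G$ as in Section 1.2, $s_{\min}(G)\ge\sqrt d-C(\sqrt r+t)$ with probability at least $1-2e^{-t^2}$.

**(T4) Symmetrization and contraction** [22, Lemma 6.3 and Theorem 4.12]. Let $T$ be a bounded set of vectors. Let $\zeta_i$ be independent bounded random variables, and let $\varepsilon_i$ be independent uniform signs, independent of the $\zeta_i$. Then

$$\Big\|\sup_{x\in T}\Big|\sum_i(\zeta_i-\mathbb E\zeta_i)|x_i|\Big|\Big\|_{L^q}\le4\,\Big\|\sup_{x\in T}\Big|\sum_i\varepsilon_i|\zeta_i|x_i\Big|\Big\|_{L^q}.$$

**(T5) Sparse sign matrices** (Bandeira and van Handel [23, Corollary 3.12], applied to the symmetric dilation). Let $\Xi\in\{-1,0,1\}^{n_1\times n_2}$ have independent symmetric entries, each nonzero with probability $p$. Then $\mathbb P(\|\Xi\|\ge3\sqrt{pn}+t)\le2ne^{-ct^2}$. Consequently

$$\big\|\,\|\Xi\|\,\big\|_{L^q}\le C\sqrt{pn}\qquad\text{for }\log(2n)\le q\le pn .$$

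**(T6) Talagrand's inequality** ([24], in moment form). Let $X_i$ be independent centered random vectors with $|X_i|\le B$ and $\|\sum_i\mathbb EX_iX_i^\top\|\le v$. Then

$$\Big\|\,\Big|\sum_iX_i\Big|\,\Big\|_{L^q}\le C\Big(\mathbb E\Big|\sum_iX_i\Big|+\sqrt{vq}+Bq\Big).$$

## 3. The deterministic inequality

Write $X_J$ for the submatrix formed by the columns of $X$ indexed by $J$. Put

$$\|X\|_{\rm col}=\sum_j|Xe_j|,\qquad\|X\|_{\rm row}=\sum_i|X^\top e_i| .$$

Both norms dominate $\|X\|_*$.

Given $\kappa\ge1$ and a parameter $\rho>0$, set

$$\alpha=\sqrt{\rho/n_2},\qquad\beta=\sqrt{\rho/n_1},\qquad\gamma=\sqrt{\frac{\kappa\rho}{n_1n_2}} .$$

Throughout this section we assume the following.

> **(A)** The subspaces $\mathcal U,\mathcal V$ are $r$-dimensional and $\kappa$-spread, $2\kappa r\le\rho\le n_0$, and
> $$\max_i|U^\top e_i|\le\delta\beta,\qquad\max_j|V^\top e_j|\le\delta\alpha .$$

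In particular $\alpha,\beta\le1$. Define

$$N(H)=\min\big\{\alpha\|A\|_{\rm col}+\beta\|B\|_{\rm row}+\|R\|_*\;:\;H=UA+BV^\top+R\big\},$$

where $A\in\mathbb R^{r\times n_2}$, $B\in\mathbb R^{n_1\times r}$ and $R\in\mathbb R^{n_1\times n_2}$. This is a norm, and $\min(\alpha,\beta)\|H\|_*\le N(H)\le\|H\|_*$.

Pairing a matrix $X$ with each of the three summands gives $|\langle X,H\rangle|\le N^\circ(X)N(H)$, where

$$N^\circ(X)=\max\Big\{\|X\|,\ \frac1\alpha\max_j|U^\top Xe_j|,\ \frac1\beta\max_i|V^\top X^\top e_i|\Big\}.\tag{2}$$

We will also use

$$N(HP_V)\le N(H).\tag{3}$$

To see this, take an optimal decomposition of $H$ and write $HP_V=BV^\top+(UAP_V+RP_V)$. Then $\|RP_V\|_*\le\|R\|_*$ and

$$\|UAP_V\|_*\le\sum_j|Ae_j|\,|V^\top e_j|\le\alpha\|A\|_{\rm col}.$$

### 3.1 Matrices with sparse columns

**Lemma 5.** *If every column of a matrix $S$ with $n_1$ rows is $\lfloor n_1/\kappa\rfloor$-sparse, then $\|U^\top S\|_*\le\delta\|S\|_*$.*

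*Proof.* We first show that, for every set $J$ of $k\ge1$ columns,

$$\det(S_J^\top P_US_J)\le\delta^{2k}\det(S_J^\top S_J).\tag{4}$$

The left side vanishes if $k>r$ or if the columns of $S_J$ are dependent. Otherwise write $S_J=QT$, with $Q\in\mathcal Q_{k,\lfloor n_1/\kappa\rfloor}$ and $T$ square. By the arithmetic–geometric mean inequality and the spread condition,

$$\det(S_J^\top P_US_J)=(\det T)^2\det(Q^\top P_UQ)\le(\det T)^2\Big(\frac{\|U^\top Q\|_F^2}{k}\Big)^k\le\delta^{2k}(\det T)^2 .$$

Since $(\det T)^2=\det(S_J^\top S_J)$, this proves (4).

The expansion in principal minors, $\det(I+uK)=\sum_Ju^{|J|}\det K_{JJ}$, now gives

$$\det(I+t^{-2}S^\top P_US)\le\det(I+t^{-2}\delta^2S^\top S)\qquad(t>0).$$

For $x\ge0$ we have $\int_0^\infty\log(1+x^2/t^2)\,dt=\pi x$. Hence every matrix $X$ satisfies

$$\pi\|X\|_*=\int_0^\infty\log\det(I+t^{-2}X^\top X)\,dt .$$

Apply this identity to $U^\top S$ and to $\delta S$. ∎

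**Lemma 6.** *Let $S\in\mathbb R^{n_1\times n_2}$ have $\lfloor n_1/\kappa\rfloor$-sparse columns. For every decomposition $S=F+R$,*

$$N(P_US)\le3\delta\big(\alpha\|F\|_{\rm col}+\|R\|_*\big).$$

*Proof.* On $\mathbb R^{r\times n_2}$ consider the norm

$$N_0(X)=\min\{\alpha\|X_1\|_{\rm col}+\|X_2\|_*:X=X_1+X_2\}.$$

We have $N(UX)\le N_0(X)$. The dual norm of $N_0$ is $\max\{\|Y\|,\alpha^{-1}\max_j|Ye_j|\}$. So there is a matrix $Y$ with $\|Y\|\le1$ and all column norms at most $\alpha$ such that $N_0(U^\top S)=\langle Y,U^\top S\rangle$.

Apply (T1) to the columns of $Y$, with $b=\lceil\alpha^{-2}\rceil\le2\alpha^{-2}$. This gives a partition with $\|Y_{J_t}\|\le2\alpha$ for every $t$. By Lemma 5,

$$N(P_US)\le2\alpha\sum_{t=1}^b\|U^\top S_{J_t}\|_*\le2\alpha\delta\sum_{t=1}^b\|S_{J_t}\|_* .$$

We have $\sum_t\|F_{J_t}\|_*\le\|F\|_{\rm col}$. We also have $\sum_t\|R_{J_t}\|_*\le\sqrt b\,\|R\|_*$. For $R=xy^\top$ this follows from $\sum_t|y_{J_t}|\le\sqrt b\,|y|$, and the general case follows by summing over a singular value decomposition. Since $2\alpha\sqrt b\le2\sqrt2<3$, the lemma follows. ∎

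### 3.2 Arbitrary perturbations

**Lemma 7.** *For every $H\in\mathbb R^{n_1\times n_2}$,*

$$\max\{N(P_UH),\,N(HP_V)\}\le4\delta N(H)+2\gamma\|H\|_1 .$$

*Proof.* The setting is symmetric under transposition, so it suffices to bound $N(P_UH)$. Fix an optimal decomposition $H=UA+BV^\top+R$, and let $s=\lfloor n_1/(2\kappa)\rfloor$.

Suppose $x'$ is obtained from $x\in\mathbb R^{n_1}$ by zeroing its $s$ entries of largest magnitude. Then $\|x'\|_\infty\le\|x\|_1/(s+1)$, so

$$|x'|\le\frac{\|x\|_1}{\sqrt{s+1}}\le\sqrt{\frac{2\kappa}{n_1}}\,\|x\|_1.\tag{5}$$

Write $H=S_0+F$, where $S_0$ keeps the $s$ entries of largest magnitude in each column. By (5),

$$\alpha\|F\|_{\rm col}\le\sqrt2\,\gamma\|H\|_1.\tag{6}$$

Write $B=B_0+B_1$, where $B_0$ keeps the $s$ rows of largest norm. Applying (5) to the vector of row norms and using $\rho\ge2\kappa r$, we get

$$\|B_1\|_*\le\sqrt r\,\|B_1\|_F\le\sqrt{\frac{2\kappa r}{n_1}}\,\|B\|_{\rm row}\le\beta\|B\|_{\rm row}.\tag{7}$$

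The matrix $B_0V^\top$ has at most $s$ nonzero rows. So every column of

$$S:=S_0-B_0V^\top=(UA-F)+(B_1V^\top+R)$$

has at most $2s\le n_1/\kappa$ nonzero entries. Lemma 6 and (7) give

$$N(P_US)\le3\delta\big(N(H)+\alpha\|F\|_{\rm col}\big).$$

Now $P_UH=P_US+P_UF+P_UB_0V^\top$. For the second term,

$$N(P_UF)\le\alpha\|U^\top F\|_{\rm col}\le\alpha\|F\|_{\rm col}.$$

For the third term,

$$N(P_UB_0V^\top)\le\|U^\top B_0\|_*\le\sum_i|U^\top e_i|\,|B_0^\top e_i|\le\delta\beta\|B\|_{\rm row}\le\delta N(H).$$

Add the three bounds, and use (6) together with $(1+3\delta)\sqrt2\le2$. ∎

**Proposition 8.** *Under (A), for every $M\in\mathcal M$ and every $H$,*

$$\|M+H\|_*-\|M\|_*\ge\tfrac12N(H)-8\gamma\|H\|_1.\tag{8}$$

*Proof.* Put $\omega=4\delta N(H)+2\gamma\|H\|_1$ and $W=(I-P_U)H(I-P_V)$. We have $H=W+P_UH+HP_V-P_UHP_V$. Lemma 7 and (3) therefore give

$$N(H)\le\|W\|_*+3\omega .$$

Write $M=UDV^\top$. Choose an orthogonal $r\times r$ matrix $O$ with $\langle O,D\rangle=\|D\|_*$, and set $E=UOV^\top$. Then $\langle E,M\rangle=\|M\|_*$, and $N^\circ(E)\le1$ by (A). Hence

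$$|\langle E,H\rangle|=|\langle E,P_UH\rangle|\le N(P_UH)\le\omega .$$

Let $E'$ be obtained from $W$ by replacing its nonzero singular values by $1$. Its column and row spaces are orthogonal to $\mathcal U$ and $\mathcal V$ respectively. Thus $\|E+E'\|\le1$, $\langle E',M\rangle=0$ and $\langle E',H\rangle=\|W\|_*$. It follows that

$$\|M+H\|_*\ge\langle E+E',M+H\rangle\ge\|M\|_*+\|W\|_*-\omega\ge\|M\|_*+N(H)-4\omega .$$

Since $16\delta=1/2$, this is (8). ∎

## 4. Random subspaces are spread

A basis of sparse vectors can be arbitrarily ill-conditioned, so a net of sparse vectors does not give a net of their spans. We count sign patterns instead.

**Lemma 9.** *Let $1\le k\le s\le d$ and $0<\eta<1$. There is a subset of $\mathcal Q_{k,s}$ of cardinality at most $(20d/(\eta s))^{4sk}$ such that every element of $\mathcal Q_{k,s}$ is within Frobenius distance $3\eta\sqrt k$ of it.*

*Proof.* For each $Q\in\mathcal Q_{k,s}$, fix a factorization $Q=ST$, where $S$ is $d\times k$ with $s$-sparse columns and $T$ is $k\times k$. We partition $\mathcal Q_{k,s}$ in three steps.

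*Step 1: supports.* For each column of $S$, fix a set of size $s$ containing its support, and classify $Q$ by these sets. There are at most $(ed/s)^{sk}$ classes. Within a class, the entries of $Q$ are fixed quadratic polynomials in the $sk+k^2$ free entries of $S$ and $T$. Adding unused variables, we take the number of variables to be $v=2sk$.

*Step 2: small entries.* Let $h=\eta/\sqrt d$ and $\ell=\lceil\eta^{-1}\sqrt{d/s}\,\rceil$. Then $\ell h\ge s^{-1/2}$ and $2\ell+1\le5\eta^{-1}\sqrt{d/s}$. Subdivide each class according to the signs of the polynomials

$$Q_{ij}-th,\qquad 1\le i\le d,\quad1\le j\le k,\quad t\in\{-\ell,\dots,\ell\}.$$

There are $dk(2\ell+1)\ge v$ of them. By (T2), each class splits into at most

$$\Big(\frac{8ed(2\ell+1)}{s}\Big)^{2sk}\le\big(40e\,\eta^{-1}(d/s)^{3/2}\big)^{2sk}$$

subclasses.

The set $\Lambda=\{(i,j):|Q_{ij}|>\ell h\}$ is constant on each subclass. It has at most $sk$ elements, because $\|Q\|_F^2=k$. Outside $\Lambda$, two members of a subclass differ by at most $h$ in each entry, hence by at most $\eta\sqrt k$ in Frobenius norm.

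*Step 3: large entries.* The restrictions to $\Lambda$ lie in a Euclidean ball of radius $\sqrt k$ and dimension at most $sk$. Cover this ball by at most $(3/\eta)^{sk}$ balls of radius $\eta\sqrt k$, and subdivide accordingly.

Each final cell has diameter at most $3\eta\sqrt k$. The number of cells is at most

$$\big(4800e^3\,\eta^{-3}(d/s)^4\big)^{sk}\le\big(20d/(\eta s)\big)^{4sk}.$$

Choose one element from each nonempty cell. ∎

Let $G$ be as in Section 1.2, and let $Q$ be a fixed $d\times k$ matrix with orthonormal columns. Then

$$\mathbb P(\|G^\top Q\|_F>t)\le5^{rk}\exp\big(-t^2/(8\sigma^2)\big).\tag{9}$$

To prove this, let $\Theta\in\mathbb R^{r\times k}$ have $\|\Theta\|_F=1$. We have $\langle G^\top Q,\Theta\rangle=\sum_i\langle g_i,\Theta Q^\top e_i\rangle$ and $\sum_i|\Theta Q^\top e_i|^2=1$. By independence and the Chernoff bound, this variable exceeds $t/2$ with probability at most $e^{-t^2/(8\sigma^2)}$. A union bound over a $\frac12$-net of the unit sphere, of size at most $5^{rk}$, gives (9).

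Integrating the case $k=1$ gives, for fixed $x\in\mathbb R^d$,

$$\big\|\,|G^\top x|\,\big\|_{L^q}\le C\sqrt{r+q}\;|x|.\tag{10}$$

**Proposition 10.** *There is $\kappa=\kappa(\sigma)\ge1$ such that the following holds whenever $1\le r\le d/\kappa$. With probability at least $1-Ce^{-cd}$, we have $s_{\min}(G)\ge\sqrt d/2$ and the column span of $G$ is $\kappa$-spread.*

*Proof.* For large $\kappa$, the bound on $s_{\min}(G)$ follows from (T3). On that event, the orthonormal basis $U=G(G^\top G)^{-1/2}$ satisfies

$$\|U^\top X\|_F\le\frac2{\sqrt d}\|G^\top X\|_F\qquad\text{for all }X.\tag{11}$$

Let $\eta=\delta/4$ and $s=\lfloor d/\kappa\rfloor$, so that $r\le s$ and $d/s\le2\kappa$. For $1\le k\le r$, let $\mathcal N_k$ be the set from Lemma 9. By (9), the probability that some $Q_0\in\mathcal N_k$ has $\|G^\top Q_0\|_F>\eta\sqrt{dk}/2$ is at most

$$\exp\Big(dk\Big[\frac4\kappa\log\frac{40\kappa}\eta+\frac{\log5}\kappa-\frac{\eta^2}{32\sigma^2}\Big]\Big).$$

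Choose $\kappa$ so large that the bracket is at most $-\eta^2/(64\sigma^2)$. The sum of these probabilities over $k$ is then at most $Ce^{-cd}$.

Outside these events, (11) gives $\|U^\top Q_0\|_F\le\eta\sqrt k$ for all $Q_0\in\mathcal N_k$. Hence $\|U^\top Q\|_F\le4\eta\sqrt k=\delta\sqrt k$ for all $Q\in\mathcal Q_{k,s}$. ∎

## 5. Sampling

Let $p,\theta\in(0,1]$. Let $\zeta_{ij}\in\{-1,0,1\}$ be independent, with $\mathbb P(\zeta_{ij}\ne0)=p$ and $\mathbb E\zeta_{ij}=\theta p$. For $\theta=1$ these are the indicators of a Bernoulli sample. The case $\theta<1$ is needed only for Theorem 4. Define

$$Z=\sup_{N(H)\le1}\Big|\sum_{ij}\zeta_{ij}|H_{ij}|-\theta p\|H\|_1\Big| .$$

For fixed subspaces, (T4) and (2) give

$$\|Z\|_{L^q}\le4\,\|N^\circ(\Xi)\|_{L^q},\tag{12}$$

with $\Xi$ as in (T5). We will also use the following elementary fact: if $q\ge\log n$, the maximum of at most $n$ nonnegative random variables has $L^q$ norm at most $e$ times the largest of their $L^q$ norms.

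**Proposition 11.** *There are $c_1\in(0,1]$ and $C_1\ge1$, depending only on $\sigma$, with the following property. Let $\mathcal U,\mathcal V$ be as in Theorem 1, with the pair independent of $\zeta$. Let $\kappa$ be as in Proposition 10, and set $\rho=c_1\theta^2pn_0$. If $\rho\ge C_1(r+\log n)$, then with probability at least $1-Ce^{-c\rho}$, condition (A) holds and*

$$Z\le\frac{\theta p}{32\gamma}.\tag{13}$$

*Proof.* Let $G_1,G_2$ be generating matrices. By sampling them from their conditional laws given the subspaces, we may take the pair to be independent of $\zeta$ and $\Xi$.

Take $C_1\ge2\kappa$. Then $2\kappa r\le\rho\le pn_0\le n_0$, so Proposition 10 applies to both subspaces. Let $\mathcal G$ be the event that its conclusion holds for both $G_1$ and $G_2$, and that every row of these two matrices has norm at most $\delta\sqrt\rho/2$. By Proposition 10 and by (9) with $Q=e_i$,

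$$\mathbb P(\mathcal G^c)\le Ce^{-cn_0}+2n\,5^r\exp\big(-\delta^2\rho/(32\sigma^2)\big)\le Ce^{-c\rho},$$

provided $C_1$ is large enough. On $\mathcal G$, inequality (11) gives $|U^\top e_i|\le\delta\beta$ and $|V^\top e_j|\le\delta\alpha$. So (A) holds on $\mathcal G$.

Set $q=\rho$, so that $\max\{r,\log(2n)\}\le q\le pn_0$. We bound the three terms of $N^\circ(\Xi)$, taking moments over $G_1,G_2$ and $\Xi$ together. By (T5), the spectral term has $L^q$ norm at most $C\sqrt{pn}$.

For the column term, $|\Xi e_j|^2$ is binomial with parameters $n_1$ and $p$. Thus $\mathbb E\exp(|\Xi e_j|^2)\le e^{2pn_1}$, and so

$$\big\|\,|\Xi e_j|\,\big\|_{L^q}\le C\sqrt{pn_1+q}\le C\sqrt{pn_1}.$$

Apply (11), and then apply (10) conditionally on $\Xi$:

$$\big\|\mathbf 1_{\mathcal G}\,|U^\top\Xi e_j|\,\big\|_{L^q}\le\frac2{\sqrt{n_1}}\big\|\,|G_1^\top\Xi e_j|\,\big\|_{L^q}\le C\sqrt{p(r+q)}\le C\sqrt{p\rho}.$$

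Taking the maximum over $j$ and dividing by $\alpha=\sqrt{\rho/n_2}$ gives the bound $C\sqrt{pn}$. The row term is handled in the same way, using $G_2$. No independence between $G_1$ and $G_2$ is needed.

Apply (12) conditionally on $(G_1,G_2)$ and integrate its $q$th power over $\mathcal G$. We obtain

$$\|\mathbf 1_{\mathcal G}Z\|_{L^q}\le C_2\sqrt{pn},$$

where $C_2$ depends only on $\sigma$ and not on $c_1$. By Markov's inequality,

$$\mathbb P\big(\mathcal G\cap\{Z>eC_2\sqrt{pn}\}\big)\le e^{-\rho}.$$

Finally, since $n_1n_2=n_0n$,

$$\gamma=\theta\sqrt{\frac{\kappa c_1p}{n}},\qquad\frac{\theta p}{32\gamma}=\frac{\sqrt{pn}}{32\sqrt{\kappa c_1}}.\tag{14}$$

Choose $c_1$ so small that $32eC_2\sqrt{\kappa c_1}\le1$. ∎

## 6. Proofs of the theorems

For fixed $p$, $\kappa$ and $\rho$, consider the following property of a set $\Omega$:

$$\|H\|_1\le p^{-1}\|P_\Omega H\|_1+\frac{N(H)}{32\gamma}\qquad\text{for all }H.\tag{S}$$

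For a Bernoulli sample, (S) follows from (13) with $\theta=1$.

**Lemma 12.** *Suppose (A) and (S) hold. Then every $M\in\mathcal M$ is the unique solution of (1). Moreover, for arbitrary $M,\widehat M$ with $\|\widehat M\|_*\le\|M\|_*$,*

$$\|\widehat M-M\|_1\le\frac2p\|P_\Omega(\widehat M-M)\|_1+\frac{\|M-P_UMP_V\|_*}{4\gamma}.\tag{15}$$

*Proof.* Write $w(H)=p^{-1}\|P_\Omega H\|_1$. Combining (8) and (S) gives, for every $M_0\in\mathcal M$,

$$\|M_0+H\|_*-\|M_0\|_*\ge\tfrac14N(H)-8\gamma\,w(H).\tag{16}$$

The right side is positive when $H\ne0$ and $P_\Omega H=0$. This proves the first claim.

For the second claim, put $M_0=P_UMP_V$, $\Delta=M-M_0$ and $H=\widehat M-M$. Then

$$\|M_0+H\|_*=\|\widehat M-\Delta\|_*\le\|M\|_*+\|\Delta\|_*\le\|M_0\|_*+2\|\Delta\|_* .$$

By (16), $N(H)\le8\|\Delta\|_*+32\gamma\,w(H)$. Substituting this into (S) gives (15). ∎

**From Bernoulli to uniform sampling.** Set $p=m/(2n_1n_2)$. Let $f(k)$ be the probability that (A) or (S) fails when $\Omega$ is a uniformly random set of size $k$. Property (S) is preserved when $\Omega$ is enlarged, so $f$ is nonincreasing. A Bernoulli($p$) sample $\Omega'$ is uniform given its size, and $\mathbb P(|\Omega'|\le m)\ge1/2$ by Markov's inequality. Therefore

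$$f(m)\le2\,\mathbb Ef(|\Omega'|)=2\,\mathbb P\big(\text{(A) or (S) fails for }\Omega'\big).\tag{17}$$

**Proof of Theorem 1.** Take $p=m/(2n_1n_2)$ and $\theta=1$ in Proposition 11, so that $\rho=c_1m/(2n)$. Its hypothesis holds when the constant in the theorem is large enough.

By (17), conditions (A) and (S) hold with probability at least $1-Ce^{-cm/n}$. Since $m/n$ exceeds a large constant, the prefactor can be absorbed by decreasing $c$. Lemma 12 gives (a).

By (14), $\gamma^2=\kappa c_1m/(2n\,n_1n_2)$. Dividing (15) by $n_1n_2$ gives (b). ∎

**Proof of Theorem 3.** Both subspaces are $\delta^{-2}\mu r$-spread, so we may replace $\kappa$ by $\min(\kappa,\delta^{-2}\mu r)$. This preserves the hypotheses and ensures that $\kappa\le32\sqrt{\kappa\mu r}$.

Put $\rho=\delta^{-2}(\kappa+\mu)r$ and $p=m/(2n_1n_2)$, so that $pn_0=m/(2n)$. If the constant in the theorem is large, then $\rho\le pn_0$ and $q\le pn_0$. Condition (A) then holds.

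Apply (T6) to $U^\top\Xi e_j=\sum_i\Xi_{ij}U^\top e_i$. The summands have norm at most $\sqrt{\mu r/n_1}$, and their covariances sum to $pI_r$. Thus

$$\big\|\,|U^\top\Xi e_j|\,\big\|_{L^q}\le C\Big(\sqrt{p(r+q)}+q\sqrt{\mu r/n_1}\Big).$$

The same bound holds for $V^\top\Xi^\top e_i$, with $n_2$ in place of $n_1$. Note that $\gamma/\alpha=\sqrt{\kappa/n_1}$ and $\gamma/\beta=\sqrt{\kappa/n_2}$. From (12) and (T5) we obtain

$$\frac\gamma p\|Z\|_{L^q}\le C\Big(\sqrt{\frac{\kappa\rho}{pn_0}}+\sqrt{\frac{\kappa(r+q)}{pn_0}}+\frac{q\sqrt{\kappa\mu r}}{pn_0}\Big).$$

Each of $\kappa\rho$, $\kappa(r+q)$ and $q\sqrt{\kappa\mu r}$ is at most an absolute constant times $\kappa(\kappa+\mu)r+q\sqrt{\kappa\mu r}$. So the right side is at most $1/(32e)$ when the constant in the theorem is large enough.

By Markov's inequality, (13) holds with $\theta=1$ except with probability $e^{-q}$. Now apply (17) and Lemma 12. ∎

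**Proof of Theorem 4.** Let $\zeta_{ij}$ be $1$ on the unmarked positions of $\Omega$, $-1$ on the marked positions, and $0$ outside $\Omega$. Then $\theta=1-2\tau$. For suitable $C$ and $c$, Proposition 11 gives (A) and (13) with the stated probability.

Set $\lambda=8\gamma/(\theta p)$. By (14), $\lambda=c_0/\sqrt{pn}$ with $c_0=8\sqrt{\kappa c_1}$.

Replacing $M$ by $M+H$ changes $|M_{ij}-Y_{ij}|$ by exactly $|H_{ij}|$ at an unmarked position of $\Omega$, and by at least $-|H_{ij}|$ at a marked one. By (8) and (13), the objective therefore increases by at least

$$\tfrac12N(H)-8\gamma\|H\|_1+\lambda\Big(\theta p\|H\|_1-\frac{\theta p}{32\gamma}N(H)\Big)=\tfrac14N(H).$$

This is positive for $H\ne0$. ∎

**Proof of Proposition 2.** We use the counting and coupon-collector obstructions discussed in [1]. First we show that, with probability tending to $1$, some column has fewer than $r$ observed entries.

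If $r\ge\log n$, then $m<nr$, so this always happens. Otherwise $m\le\frac23n\log n$. A Bernoulli sample with $p=\frac34(\log n)/n$ has at least $m$ elements with probability tending to $1$. Its columns are empty independently, each with probability $n^{-3/4+o(1)}$, so some column is empty with probability tending to $1$. By monotonicity the same holds for $\Omega$.

Let $j$ be a column with fewer than $r$ observed entries. Choose a unit vector $a\in\mathbb R^r$ such that $Ua$ vanishes at the observed positions of that column. Both $j$ and $a$ can be chosen as functions of $(U,\Omega)$. The matrices

$$M_t=U(\Sigma V^\top+t\,ae_j^\top),\qquad t\in\mathbb R,$$

have rank at most $r$ and agree with $M$ on $\Omega$.

The nuclear norm is differentiable at the full-row-rank matrix $\Sigma V^\top$, with gradient $V^\top$. Hence the derivative of $\|M_t\|_*$ at $t=0$ is $e_j^\top Va$. Given $(U,\Omega)$, the vector $Va$ is uniform on the unit sphere, so this derivative is almost surely nonzero. Thus $M$ is not a minimizer of (1). ∎
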